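\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}\newcommand{\te}{\tilde e}
\newcommand{\tX}{\tilde X}\newcommand{\tY}{\tilde Y}

\title[The Rothenberg--Steenrod spectral sequence for $E_8$]{On the differentials in the Rothenberg--Steenrod spectral sequence for the mod 3 cohomology of the classifying space of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Rothenberg--Steenrod spectral sequence for the mod $3$ cohomology of $BE_8$ has exactly two nonzero differentials, $d_2$ and $d_3$, and we compute the Poincar\'e series of $H^*(BE_8;\mathbb F_3)$. We deduce that this ring maps onto the Weyl group invariants and is not detected by elementary abelian subgroups.
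\end{abstract}

\maketitle

\section{Introduction}

The Rothenberg--Steenrod spectral sequence computes the mod $p$ cohomology of the classifying space of a connected compact Lie group $G$ from the Hopf algebra $H^*G$. It has the form
\[
E_2^{s,q}=\mathrm{Cotor}^{s,q}_{H^*G}(\mathbb F_p,\mathbb F_p)\Longrightarrow H^{s+q}BG,\qquad d_r\colon E_r^{s,q}\to E_r^{s+r,q-r+1}.
\]
If $p$ is odd and $G$ is simple and simply connected, it collapses at the $E_2$--level unless $(G,p)=(E_8,3)$; see \cite{KM12}. Kameko and Mimura \cite{KM07} proved that it does not collapse in this remaining case. Their proof compares degrees of generators and does not locate a differential. They later treated the spinor groups at $p=2$ \cite{KM08}, and Kameko \cite{Ka} showed that the mod $3$ Chern class $c_{162}$ of the adjoint representation of $E_8$ is nonzero. The computation of $H^*(BE_8;\mathbb F_3)$ is recorded as open in \cite{KM12,Ka}. In this paper we determine it additively.

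\begin{Theorem}\label{main}
In the Rothenberg--Steenrod spectral sequence for $H^*(BE_8;\mathbb F_3)$, the differential $d_r$ is nonzero if and only if $r=2$ or $r=3$. The lowest total degrees supporting a nonzero $d_2$ and a nonzero $d_3$ are $108$ and $128$, respectively.
\end{Theorem}

The proof identifies all permanent cycles. To state the resulting formula, put
\begin{align*}
F(t,z)&=\frac{1+t^9z}{(1-t^4)(1-t^{26}z^2)(1-t^{62}z^2)},\qquad
C(t,z)=F\cdot\frac{(1+t^{21}z)(1+t^{57}z)}{(1-t^{108})(1-t^{144})},\\
Z(t,z)&=\frac{F}{(1-t^{324})(1-t^{432})}\Big\{(1+t^{170}z^2+t^{340}z^4)\big(1+(t^{21}+t^{57}+t^{165})z\big)\\
&\hspace{36mm}+t^{78}z^2\big(1+t^{108}+t^{144}+(t^{278}+t^{314}+t^{422})z^2\big)\Big\},
\end{align*}
and write $(1+tz)Z(t,z)-tz\,C(t,z)=\sum_{h\ge0}R_h(t)z^h$.

\begin{Theorem}\label{series}
The Poincar\'e series of $H^*(BE_8;\mathbb F_3)$ is
\[
\prod_{d\in\{4,16,24,28,36,40,48,60\}}\frac1{1-t^d}\;+\;(1+t^{-1})\sum_{h\ge1}\ \sum_{0\le 4i<h}t^{-4i}R_h(t).
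\]
\end{Theorem}

Let $T$ be a maximal torus of $G=E_8$ and $W_G$ the Weyl group.

\begin{Theorem}\label{appl}
\begin{enumerate}
\item The restriction $H^*(BE_8;\mathbb F_3)\to H^*(BT;\mathbb F_3)^{W_G}$ is onto.
\item There is a nonzero class in $H^{113}(BE_8;\mathbb F_3)$ which restricts to zero on every elementary abelian $3$--subgroup.
\end{enumerate}
\end{Theorem}

Part (1) is the one case left open in the conjecture of \cite{KM12} that this restriction is onto for all simply connected simple groups at odd primes. Part (2) shows that Adams' detection conjecture fails for a simply connected group; Fan \cite{Fan} disproved it for $PU(p^2)$. We do not solve the multiplicative extension problem.

The $E_2$--term was computed by Mimura and Sambe \cite{MS}. In Section 2 we describe it in another way, through Tate cohomology, and define the subalgebra which will turn out to be the permanent cycles. In Section 3 we set up auxiliary spectral sequences. In Section 4 we restrict classes to a nontoral elementary abelian subgroup. In Section 5 we study $d_2$ and $d_3$. The theorems are proved in Sections 6 and 7. We use both the noncollapsing theorem and the ring of invariants obtained in \cite{KM07}.

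\section{The cotorsion product}

From now on $k=\mathbb F_3$ and $G=E_8$. For an element of $E_r^{s,q}$, we call $s+q$ its degree and $s$ its filtration. By Kono and Mimura \cite{KoM},
\[
H^*G=\Gamma\otimes\Lambda(x_3,x_7,x_{15},x_{19},x_{27},x_{35},x_{39},x_{47}),\qquad \Gamma=k[x_8,x_{20}]/(x_8^3,x_{20}^3),
\]
where $x_3,x_7,x_8,x_{19},x_{20}$ are primitive and the other reduced coproducts are
\begin{gather*}
\bar\phi x_{15}=x_8\otimes x_7,\qquad \bar\phi x_{27}=x_8\otimes x_{19}+x_{20}\otimes x_7,\qquad \bar\phi x_{39}=x_{20}\otimes x_{19},\\
\bar\phi x_{35}=x_8\otimes x_{27}-x_8^2\otimes x_{19}+x_{20}\otimes x_{15}+x_8x_{20}\otimes x_7,\\
\bar\phi x_{47}=-x_8\otimes x_{39}-x_{20}\otimes x_{27}-x_8x_{20}\otimes x_{19}+x_{20}^2\otimes x_7.
\end{gather*}
Up to sign and modulo $(x_8,x_{20})$, the reduced power $\wp^3$ sends $x_{15},x_{27},x_{35}$ to $x_{27},x_{39},x_{47}$.

The dual $D=k[\partial_1,\partial_2]/(\partial_1^3,\partial_2^3)$ of $\Gamma$ acts on $\Gamma$ by partial derivatives. Let $V'\subset\Gamma$ be spanned by the monomials other than $x_8^2x_{20}^2$, let $V=V'/k$, and let $b_n\in V$ be the monomial of degree $n$. The formulas above say that $x_7,\dots,x_{47}$ span a $\Gamma$--comodule isomorphic to $V$, with $x_{n-1}\leftrightarrow\pm b_n$. Put $S=k[a]\otimes\mathrm{Sym}(V)$, where $a=[x_3]$. The coproduct preserves the number of odd generators, so the change-of-rings spectral sequence collapses and gives an isomorphism of algebras
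\[
E_2=H^*(D;S).
\]
Here $H^h(D;S^n)$ has filtration $h+n$. We call $h$ the \emph{height}; it is congruent to the degree modulo $4$. Superscripts such as $M^{\ge0}$ refer to height.

We have $H^*(D;k)=k[X,Y]\otimes\Lambda(e_1,e_2)$, where $e_1=[x_8]$, $e_2=[x_{20}]$, $X=\pm\langle e_1,e_1,e_1\rangle$ and $Y=\pm\langle e_2,e_2,e_2\rangle$. For a $k[X,Y]$--module $M$, let $\check H^0M$ and $\check H^1M$ be the kernel and cokernel of $M_X\oplus M_Y\to M_{XY}$, the subscripts denoting localization. For a complex, we call the homotopy fibre of this map its \v Cech complex. As an algebra, $D$ is the group algebra of $(\mathbb Z/3)^2$. So the following hold for a finite-dimensional $D$--module $M$.
\begin{enumerate}
\item[(A)] If $M\otimes\bar k$ is free over $\bar k[\partial]/(\partial^3)$ for every $\partial=\partial_1+\nu\partial_2$, $\nu\in\bar k$, then $H^*(D;M)_X=0$ \cite{AS}.
\item[(B)] The \v Cech complex of the cochains of $D$ with coefficients in $M$ computes Tate cohomology $\hat H^*(D;M)$, compatibly with the maps from $H^*(D;M)$ \cite{Gr}. Thus, with $H=H^*(D;M)$, there is an exact sequence
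\[
0\to(\check H^1H)^{h-1}\to\hat H^h(D;M)\to(\check H^0H)^h\to0.
\]
\end{enumerate}

Let $C=k[a,c,X,Y,N,N']\otimes\Lambda(e_1,e_2,e_3)$, graded as follows.
\[
\begin{array}{c|cccccccccc}
&a&e_1&e_2&e_3&X&Y&N&N'&c&f,f'\\\hline
\text{degree}&4&9&21&57&26&62&108&144&-4&-1\\
\text{filtration}&1&1&1&2&2&2&3&3&-1&0\\
\text{height}&0&1&1&1&2&2&0&0&-4&-1
\end{array}
\]
In $C_{XY}\otimes\Lambda(f)$ put $f'=f\pm e_1e_2e_3/XY$. Let $\Phi$ be the free $k[X,Y]$--submodule with basis
\[
\begin{array}{lll}
\text{height }0:&1,\ fe_1,\ fe_2,\ fe_3&(0,8,20,56),\\
\text{height }1:&e_1,\ e_2,\ e_3,\ Xf,\ Yf',\ fe_1e_2,\ fe_1e_3,\ fe_2e_3&(9,21,57,25,61,29,65,77),\\
\text{height }2:&e_1e_2,\ e_1e_3,\ e_2e_3,\ fe_1e_2e_3&(30,66,78,86),
\end{array}
\]
where the degrees are listed on the right. Put $A=\Phi[a,c]$ and $\cE=A[N,N']$. Then $\cE_X=C_X\otimes\Lambda(f)$, $\cE_Y=C_Y\otimes\Lambda(f')$ and $\cE=\cE_X\cap\cE_Y$. In particular $\cE$ is an algebra, and likewise so are $\Phi$ and $A$. All lists of elements of given degree and filtration below are read off from this basis.

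\begin{Proposition}\label{E2}
For a suitable sign in $f'$, there is a surjective algebra map $E_2\to\cE^{\ge0}$. Its kernel is $\mathfrak t=\partial_1^2\partial_2^2S$, which has height $0$. Up to sign, it sends $b_{16}^3,b_{40}^3,b_{36}^3,b_{48}^3$ to $cX^2,cY^2,N,N'$.
\end{Proposition}

\begin{proof}
We also grade by the exponents of $x_8$ and $x_{20}$, and call this the weight.

\textbf{Step 1.} The coefficient of $x_8^2x_{20}^2$ in a product defines a nondegenerate invariant symmetric form on $V$. Let $q\in\mathrm{Sym}^2V$ be the dual form. Since $\dim V=7$, the line $kq$ is a $D$--summand.

Fix $\partial=\partial_1+\nu\partial_2$. Then $V\otimes\bar k$ is a sum of Jordan blocks $J_2\oplus J_2\oplus J_3$, generated by $x_8^2$, $\partial(x_8^2x_{20}^2)$ and $x_8^2x_{20}$. These generators span the same space as $b_{16},b_{36},b_{48}$. Hence $\bar S=\mathrm{Sym}(V)/(b_{16}^3,b_{36}^3,b_{48}^3)$ becomes $S_2\otimes S_2\otimes S_3$ over $\bar k$, where
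\[
S_3=\bar k[u,v,w]/(u^3),\qquad \partial u=v,\quad\partial v=w,\quad \partial w=0,\qquad S_2=S_3/(w).
\]
In polynomial degree $n\ge2$ we have $S_2^n=J_3$. The sequences $0\to S_3^{n-1}\to S_3^n\to S_2^n\to0$ then show that $S_3^n$ is free for $n\ge1$. Since $J_2\otimes J_2=J_1\oplus J_3$, the module $\bar S/(k\oplus V\oplus kq)$ is free for $\partial$. The three cubes form a regular sequence of invariants, so (A) gives
\[
(E_2)_X=k[a,b_{16}^3,b_{36}^3,b_{48}^3]\otimes H^*(D;k\oplus V\oplus kq)_X.
\]

\textbf{Step 2.} As $\Gamma$ is free, $H^{>0}(D;V')$ is free over $H^*(D;k)$ on the class $e_3$ of the extension $0\to V'\to\Gamma\to k\to0$, which has weight $(2,2)$. By weights, the map induced by $k\subset V'$ kills $e_1,e_2,X,Y$. So, for $h\ge1$, we have
\[
0\to H^{h-1}(D;k)e_3\to H^h(D;V)\to H^{h+1}(D;k)\to0.
\]
Let $Xf$ and $Yf'$ be the lifts of $X$ and $Y$ of weights $(3,0)$ and $(0,3)$. The class $e_3\in H^1(D;V)$ is that of $0\to V\to\Gamma/k\to k\to0$, the dual of $0\to k\to V'\to V\to0$. Hence pairing with $e_3$ is the connecting map up to sign, and $fe_3=\pm q$. With $c=b_{16}^3/X^2$ we obtain $(E_2)_X=C_X\otimes\Lambda(f)$.

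The same argument applies with $x_8$ and $x_{20}$ exchanged. By weights, $b_{40}^3=\pm cY^2$, and $Y(Xf)-X(Yf')$ is a scalar multiple of $e_1e_2e_3$. The scalar is nonzero. Otherwise, by (B), $f$ would lift to a class in $\hat H^{-1}(D;V)$ with boundary $1\in\hat H^0(D;k)$, so that $1\in\partial_1^2\partial_2^2V'=0$.

\textbf{Step 3.} Now $\check H^0E_2=\cE$. The module $\check H^1E_2=\check H^1\cE$ has height at most $-2$, because the basis of $\Phi$ has height at most $2$. By (B), $\hat H^{\ge0}(D;S)=\cE^{\ge0}$.
\end{proof}

We write $y_{48}=cX^2$, $y_{84}=cXY$, $y_{120}=cY^2$. The algebra $A^{\ge0}$ is generated by $\Phi[a]$, these three elements, and the elements $cXe_ie_j$, $cYe_ie_j$. The signs of the generators will be fixed in Section 5. Put
\begin{gather*}
\delta=X\frac{\partial}{\partial N}+Y\frac{\partial}{\partial N'},\qquad W=XN'-YN,\qquad \omega=NN'(XN'+YN),\\
O=k[a,c,X^{\pm1},Y,W,N^3],\qquad L=O\otimes\Lambda(e_1,e_3,f).
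\end{gather*}
Then $\cE_X$ is a free $L$--module on $N^i$ and $N^ie_2$ for $0\le i\le2$. Define subalgebras
\[
Z^+=\{x\in\cE\mid e_2\delta x=0\},\qquad Z=\cE\cap\big(L+Le_2+(Y,e_3)LNe_2\big).
\]
We have $A\subset Z\subset Z^+$ and $Z^+_X=L\{1,e_2,Ne_2,N^2e_2\}$. Neither $\cE/Z$ nor $\cE/Z^+$ has $X$--torsion. Let
\[
\cG=\{X,\ Y,\ W,\ e_1,\ e_2,\ e_3,\ N'e_2,\ Ne_2e_3,\ \omega e_2e_3\}.
\]
For $y\in\cG$, we denote by $y^\flat$ any homogeneous element of $Z$ with $\partial y^\flat/\partial f=y$. Examples are $Xf$, $Yf'$ and $XfN'-Yf'N$ for the first three, and $fy$ for the others.

\begin{Proposition}\label{Z}
\begin{enumerate}
\item $C\cap Z$ is free over $k[a,c,X,Y,N^3,N'^3]\otimes\Lambda(e_1)$ on
\[
\{1,W,W^2\}\cdot\{1,e_2,e_3,N'e_2\}\quad\text{and}\quad\{1,N,N',WN,WN',\omega\}\cdot e_2e_3.
\]
\item For $h\ge0$, the derivation $\partial/\partial f$ gives exact sequences
\[
0\to C^h\to\cE^h\to C^{h+1}\to0,\qquad 0\to (C\cap Z)^h\to Z^h\to(C\cap Z)^{h+1}\to0.
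\]
For any choice of the $y^\flat$, the algebra $Z^{\ge0}$ is spanned by the monomials of nonnegative height in $a,c,N^3,N'^3$, the elements of $\cG$, and at most one $y^\flat$. In particular $Z^{\ge0}=A^{\ge0}$ in degrees below $164$.
\item $\check H^1Z$ and $\check H^1Z^+$ vanish in heights $\ge3$.
\end{enumerate}
\end{Proposition}

\begin{proof}
On $P=k[X,Y,N,N']$ the derivation $\delta$ is linear over $P_0=k[X,Y,N^3,N'^3]$. Its square sends
\[
N^2,\ NN',\ N'^2,\ N^2N',\ NN'^2,\ N^2N'^2\quad\text{to}\quad 2X^2,\ 2XY,\ 2Y^2,\ 2XW,\ -2YW,\ 2W^2.
\]
Hence $\ker\delta^2=P_0\{1,N,N',WN,WN',\omega\}$. As $\delta\omega=W^2$, we get $\ker\delta=P_0\{1,W,W^2\}$. In $C\cap Z$, the coefficients of $1$ and $e_3$ range over $\ker\delta$, and that of $e_2e_3$ ranges over $\ker\delta^2$. That of $e_2$ ranges over $\delta^{-1}(Y\ker\delta)=\ker\delta\oplus N'\ker\delta$. This proves (1).

The elements of positive height in $C$ lie in the ideal $(X,Y,e_1,e_2,e_3)$, and those in $C\cap Z$ lie in the ideal generated by $\cG$. So (2) follows from the existence of the $y^\flat$.

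Both $C\cap Z$ and $C\cap Z^+=(\ker\delta\oplus Pe_2)[a,c]\otimes\Lambda(e_1,e_3)$ are free over $k[X,Y]$ on elements of height at most $6$. So their $\check H^1$ has height at most $2$. After inverting $X$ or $Y$, the second sequence in (2) and its analogue for $Z^+$ are exact in all heights. This gives (3).
\end{proof}

\section{Auxiliary spectral sequences}

We use Deligne's d\'ecalage, in the form employed in \cite{GIKR}. For a finite $G$--complex $K$, let $\cR(K)$ be the filtered complex whose $q$-th stage is $\mathrm{Tot}\,\tau^{\le q}C^*(G^\bullet\times K)$. A class of degree $n$ in the $q$-th stage has filtration $n-q$. We regard $\cR(K)$ as a $k[\lambda]$--module, where $\lambda$ maps each stage to the next. Then $\cR=\cR(\mathrm{pt})$ is an $E_\infty$--algebra, and $\cR(K)/\lambda$ is the cobar complex of $H^*K$. The $\cR$--module $\cR(K)$ is finite, because $G$ acts trivially on the layers of the Postnikov filtration of $C^*K$.

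For a finite $\cR$--module $\cM$, let $\pi^{n,s}(\cM)$ be its cohomology in degree $n$ and filtration $s$. For fixed $n$ it vanishes for large $s$. Put $E_2(\cM)=\pi(\cM/\lambda)$ and $H(\cM)=\pi(\cM)/(\lambda-1)$. The exact sequence
\[
\pi^{n,s+1}(\cM)\xrightarrow{\lambda}\pi^{n,s}(\cM)\to E_2^{s,n-s}(\cM)\xrightarrow{\Delta}\pi^{n+1,s+2}(\cM)\xrightarrow{\lambda}\pi^{n+1,s+1}(\cM)
\]
gives a spectral sequence converging to $H(\cM)$. If $\Delta x=\lambda^{r-2}y$, then $d_rx$ is the reduction of $y$. The group $\cB_r(\cM)\subset E_2(\cM)$ of boundaries of $d_2,\dots,d_r$ consists of the reductions of the classes killed by $\lambda^{r-1}$.

For $\cM=\cR$ we omit $\cM$. This is the Rothenberg--Steenrod spectral sequence, and $\pi^{n,s}$ is the image of $H^n(BG,B_{s-1})\to H^n(BG,B_{s-2})$, where $B_s$ is the $s$-th stage of the bar construction. So Steenrod operations act on $\pi$ and on $E_2$. They preserve $s$, satisfy the Cartan formula, and commute up to sign with the maps above. By the Cartan formula they pass to $\cE^{\ge0}$ and $\cE_X$.

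Let $T'$ be the extension of $T$ by $-1\in W_G$ in the normalizer. Then $H^*(G/T')$ is the part of $H^*(G/T)$ in degrees divisible by $4$. The comodule algebra $H^*(G/T)$ maps onto $\Gamma\subset H^*G$ \cite{Kac}, so it is free over $D$ by the Milnor--Moore theorem. Hence so is its summand $H^*(G/T')$.

Put $\cT=\cR(G/T')$, and let $\cJ$ be the fibre of $\cR\to\cT$. Let $\cJ^j$ be its $j$-th tensor power over $\cR$; for $j<0$ we use the dual $\cJ^\vee$. With $M=H^*(G/T')/k$ and the same convention, we have $E_2(\cJ^j)=H^{*-j}(D;S\otimes M^{\otimes j})$. By dimension shifting, this is zero in heights below $j$, maps onto $\hat H^j(D;S)$ in height $j$, and equals $\hat H^h(D;S)$ in height $h>j$. The maps $\cJ^{j+1}\to\cJ^j$ induce isomorphisms of spectral sequences after inverting $X$ or $Y$, which are permanent cycles by Lemma \ref{low} below. Tensor product and evaluation give pairings $\cJ^i\otimes\cJ^j\to\cJ^{i+j}$ for $j\ge0$, $i+j\geq0$. Up to sign, they induce the product of Tate cohomology.

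\begin{Lemma}\label{level}
\begin{enumerate}
\item $\pi(\cJ^j\otimes\cT)$ and $\pi(\cJ^j\otimes\cT^\vee)$ lie in degrees congruent to $j$ modulo $4$.
\item All boundaries in $E_2(\cJ^j)$ have height greater than $j$, and the kernel of $E_2(\cJ^j)\to\hat H^*(D;S)$ consists of permanent cycles.
\item For $0\le h\le3$, every class of $\pi$ of degree congruent to $h$ modulo $4$ lifts to $\pi(\cJ^h)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The modules in (1) have free coefficients, so their $E_2$--terms lie in height $j$. This proves (1) and shows that they have no differentials. The map $E_2(\cJ^j)\to E_2(\cJ^j\otimes\cT)$ is injective in height $j$. The image of $E_2(\cJ^j\otimes\cT^\vee)\to E_2(\cJ^j)$ is the image of $\partial_1^2\partial_2^2$. This proves (2). Part (3) follows from (1) and the cofibre sequences $\cJ^{j+1}\to\cJ^j\to\cJ^j\otimes\cT$.
\end{proof}

By (2), for $j\ge0$ we may regard the differentials of $\cJ^j$ as defined on subquotients of $\cE^{\ge j}$, with values in subquotients of $\cE^{>j}$.

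\section{A nontoral elementary abelian subgroup}

We also write $a$ for the generator of $H^4BG$. With $Q_i$ the Milnor operations, put
\[
\te_i=Q_ia,\qquad \tX=Q_1\te_2=-\beta\wp^1\te_2,\qquad\tY=Q_1\te_3=-\beta\wp^1\te_3.
\]
By instability, $\te_{i+1}=\wp^{3^i}\te_i$ for $i\ge1$. Since $Q_i$ is a commutator with $\beta$ and $\beta a=0$, there are classes $\xi_i$ with $\beta\xi_i=\te_i$.

\begin{Proposition}\label{detect}
\begin{enumerate}
\item $\tX^2\tY\te_1\te_2\te_3$ is not divisible by $a^3$.
\item $a^{10}\te_1,\ a^7\te_2,\ a^6\wp^1\te_2,\ a^5\xi_1\te_2$ are linearly independent.
\item Consider the map
\begin{gather*}
H^{48}BG\oplus H^{84}BG\oplus H^{120}BG\to H^{110}BG\oplus H^{146}BG,\\
(v_0,v_1,v_2)\mapsto(\tY v_0-\tX v_1,\ \tY v_1-\tX v_2).
\end{gather*}
The following twelve classes are linearly independent in its cokernel:
\[
\begin{array}{ll}
\text{degree }110:&a^{20}\te_1\te_2,\ a^{11}\te_1\te_3,\ a^8\te_2\te_3,\ a^6\xi_3\te_1\te_2;\\
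\text{degree }146:&a^{29}\te_1\te_2,\ a^{20}\te_1\te_3,\ a^{17}\te_2\te_3,\ a^{15}\xi_3\te_1\te_2,\\
&a^{21}\tY,\ a^{19}\xi_1\tY,\ a^{16}\xi_2\tY,\ a^7\xi_3\tY.
\end{array}
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $G_0=SU(9)/\mu_3\subset G$. Its centre $\mathbb Z/3$ and the image $\Pi_0=(\mathbb Z/3)^4$ of the Heisenberg group $3^{1+4}\subset SU(9)$ generate a subgroup $\Pi=\mathbb Z/3\times\Pi_0$. Write
\[
H^*B\Pi=k[t,t_1,\dots,t_4]\otimes\Lambda(u,u_1,\dots,u_4),\qquad \beta u=t,\quad\beta u_j=t_j.
\]
A generator $w$ of $H^2BG_0$ restricts to the extension class $\sigma=u_1u_2+u_3u_4$.

Since $\beta a=0$, the pullback of $a$ to $B\mathbb Z/3\times BG_0$ is $\epsilon't^2+\epsilon\beta(uw)+a$. On $T$, the class $a$ is the quadratic form of the $E_8$ lattice, up to sign. The centre of $G_0$ is generated by the exponential of a third of the lattice vector $(\frac13,\dots,\frac13,-\frac83)$, whose squared length is $8$. Hence $\epsilon,\epsilon'\ne0$. The restriction of $a$ to $\Pi_0$ is killed by $\beta$ and invariant under $SL_2(k)\times SL_2(k)$, which acts by conjugation in $G_0$. Invariance under $-1$ makes it a quadratic polynomial in the $t_j$, and then it is zero. Therefore, on $\Pi$,
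\[
a=\pm t^2+b,\qquad b=\epsilon\beta(u\sigma),\qquad a^3=\pm t^6.
\]

(1) Modulo $t^3$ we have $\te_i\equiv\epsilon(tQ_i\sigma+uQ_i\beta\sigma)$, $\tX\equiv\epsilon tQ_1Q_2\sigma$ and $\tY\equiv\epsilon tQ_1Q_3\sigma$. The $Q_iQ_j\sigma$ with $i\ne j$ are nonzero polynomials. The forms $Q_1\sigma,Q_2\sigma,Q_3\sigma$ are linearly independent over $k[t_1,\dots,t_4]$, by the nonvanishing of the Moore determinant. So $\te_1\te_2\te_3$ has $t$--adic order $2$, and $\tX^2\tY\te_1\te_2\te_3$ has order $5$.

(2) On $\Pi$, the classes $a$ and $\tX$ are not zero divisors, and $\te_1\te_2\neq0$. Applying $\beta$ to a linear relation removes the last two terms. Multiplying by $\te_2$ or $\te_1$ then removes the first two.

(3) Restrict to $\Pi$ and set $t=1$. Put $T_j=t_j^3-t_j$ and $U_j=u_j-ut_j$, and let $\langle\ ,\ \rangle$ be the standard symplectic form. Then $b=\epsilon(U_1U_2+U_3U_4)$ and
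\begin{gather*}
\te_1=\epsilon\langle T,U\rangle,\qquad\te_2=\te_1+\epsilon\langle T^3,U\rangle,\qquad\te_3=\te_2+\epsilon\langle T^9,U\rangle,\\
\tX=\epsilon\langle T^3,T\rangle,\qquad\tY=\tX+\epsilon\langle T^9,T\rangle,\qquad Q_2\te_3=\tY-\tX+\tX^3.
\end{gather*}
Applying $Q_1Q_2$ to $b^2\te_3=0$ gives
\[
\te_1\te_2\te_3=\tY x-\tX x',\qquad x=b(\te_2-\te_1),\quad x'=b(\te_3-\te_1+\tX^2\te_1).
\]
At a common zero of $\tX$ and $\tY$, the vectors $T,T^3,T^9$ span an isotropic subspace, so $T$ lies in a plane defined over $k$. Hence $\tX,\tY$ is a regular sequence. Let $\rho$ set $t_2=t_4=0$; it kills $\tX$ and $\tY$. By regularity,
\begin{equation}\tag{$*$}
(\tY p_1-\tX p_1',\ \tY p_2-\tX p_2')=(\tY v_0-\tX v_1,\ \tY v_1-\tX v_2)\ \Longrightarrow\ \rho p_1'=\rho v_1=\rho p_2.
\end{equation}

Suppose that a combination of the twelve classes lies in the image. Apply $\beta$ and then $(*)$. If $\nu,\nu',\nu_1,\nu_2,\nu_3$ are the coefficients of the five classes involving a $\xi_i$, we get
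\[
\rho(\nu'a^{15}x-\nu a^6x'+\nu_1a^{19}\te_1+\nu_2a^{16}\te_2+\nu_3a^7\te_3)=0.
\]
The $\rho\te_i$ are linearly independent over $k$, so the part linear in $U$ gives $\nu_1=\nu_2=\nu_3=0$. Multiplication by $b$ is injective on linear forms in $U$, so the cubic part gives $\nu=\nu'=0$. The three classes $\rho(\te_i\te_j)$ are also independent, since their span contains multiples of $U_2U_4$ of degrees $4$, $10$ and $12$ in $T$. So applying $\rho$ removes six more coefficients. Finally $(*)$ and $\rho a^{21}\ne0$ remove that of $a^{21}\tY$.
\end{proof}

\section{The differentials $d_2$ and $d_3$}

\begin{Lemma}\label{low}
The classes $\te_1,\te_2,\te_3,\tX,\tY,\xi_1,\xi_2,\xi_3$ have leading terms $e_1$, $e_2$, $e_3$, $X$, $Y$, $fe_1$, $fe_2$, $fe_3$ up to sign. Every element of $A^{\ge0}$ of degree at most $120$ is a permanent cycle.
\end{Lemma}

\begin{proof}
By Proposition \ref{detect}(1), none of $\te_1,\te_2,\tX,\tY$ lies in $(a^3)$, and $\te_3\notin(a^3,\te_1)$. In degrees $9$, $21$, $26$, the $E_2$--term has bases $\{e_1\}$, $\{e_2,a^3e_1\}$, $\{X\}$. This gives the leading terms of $\te_1,\te_2,\tX$. Since $\beta$ does not lower filtration, $\xi_1$ and $\xi_2$ have leading terms $\pm fe_1$ and $\pm fe_2$, and that of $\wp^1\te_2$ is $\pm Xf$ plus a multiple of $ae_2$. So $Xf$ is permanent and $\beta(Xf)=\pm X$.

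In degree $49$, a basis is $a^{10}e_1,a^7e_2,a^6Xf,a^5fe_1e_2$. By Proposition \ref{detect}(2) there are no boundaries there, so $y_{48}$ is permanent. In degrees $57$ and $62$, the basis elements other than $e_3$ and $Y$ are $y_{48}e_1$ and products of $a^3$ with permanent cycles. This gives the leading terms of $\te_3$ and $\tY$. As before, $\xi_3$ and $\wp^1\te_3$ then have leading terms $\pm fe_3$ and $\pm Yf'$. Also $y_{120}=\pm\wp^9\wp^9y_{48}$ is permanent, as one computes in $S$.

The remaining generators of degree at most $120$ are $y_{84}$, $cYe_1e_2$ and the $cXe_ie_j$. Let $r$ be minimal such that $d_ry\ne0$ for one of them, say $y$. The element $Xy$ is a product of permanent cycles, so $Xd_ry$ is hit by a shorter differential from degree $78$, $110$, $114$ or $126$. In these degrees $E_2$ is spanned by products of generators of $A^{\ge0}$ of degree at most $120$. So $Xd_ry=0$ in $\cE$, a contradiction.
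\end{proof}

We choose signs so that $\te_i,\tX,\tY$ have leading terms $e_i,X,Y$, and so that $\beta f=1$. The Bockstein kills the other generators of $\cE_X$ for reasons of degree and filtration, so $\beta=\partial/\partial f$. In degrees at most $108$ the module $\pi$ has no $\lambda$--torsion, and we regard the classes of Lemma \ref{low} as elements of $\pi$ in their exact filtrations. Let $\tilde y_{48}\in\pi$ lift $y_{48}$. Since $E_2$ vanishes in degree $53$ and filtrations $3$ and $4$, we have in $\pi$
\begin{equation}\label{Q1}
\begin{gathered}
Q_1a=\te_1,\qquad Q_1\te_2=\lambda\tX,\qquad Q_1\te_3=\tY,\\
Q_1\te_1=Q_1\tX=Q_1\tY=0,\qquad Q_1\tilde y_{48}\in\lambda^2\pi.
\end{gathered}
\end{equation}

\begin{Lemma}\label{W}
For a suitable sign of $N'$, a Massey product $\tilde W\in\langle\te_3,\te_3,\te_3\rangle\subset\pi^{170,5}$ reduces to $\pm W$.
\end{Lemma}

\begin{proof}
In this bidegree $E_2$ has basis $XN',YN$. Pass to the quotient Hopf algebra of $H^*G$ in which all odd generators except $x_{35}$ vanish. There $e_3$ becomes $\pm b_{36}e_2$, so $\langle e_3,e_3,e_3\rangle$ becomes $\pm b_{36}^3Y$ modulo nilpotents. Thus the coefficient of $YN$ is nonzero. Using $x_{47}$ we see the same for $XN'$.
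\end{proof}

\begin{Proposition}\label{d2}
There are $\kappa_0\in k$ and $\kappa\in k^\times$ such that, with $u=\kappa_0+\kappa ac$,
\[
d_2=\theta\delta,\qquad\theta=e_2\mu,\qquad\mu=uY+\kappa ce_1e_3.
\]
After inverting $X$, we have $d_3(Ne_2)=\alpha e_2$, where $\alpha\in L$ has height at least $1$ and
\[
\alpha\equiv-uX^2e_3\mod(e_1,f).
\]
\end{Proposition}

\begin{proof}
By \cite[Theorem 1.1]{KM07}, the spectral sequence does not collapse. Let $d_r$ be its first nonzero differential. It vanishes on $A_X$ and on $W$, so $Xd_rN'=Yd_rN$. Hence $d_r=\theta\delta$ for a nonzero $\theta\in A$ of degree $83$ and height at least $-1$.

Write $\Delta N=\lambda^{r-2}\eta$, where $\eta$ reduces to $X\theta$. By Lemma \ref{low}, all elements of degrees $109$ and $113$ are permanent. So $\pi$ has no $\lambda$--torsion in degrees $110$ and $114$, and $\beta\eta=Q_1\eta=0$. In particular $\theta\in C$. The only monomial divisible by $c^2$ that can occur in $\theta$ is $ac^2X^3e_1$. Therefore
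\[
p:=X^2\theta=g_1e_1+g_2e_2+g_3e_3+g_4e_1e_2e_3,\qquad g_i\in k[a,X,Y,y_{48}].
\]
Let $\tilde p\in\pi$ be the same polynomial in the chosen lifts. Then $\tX\eta=\tilde p+\lambda\tilde\rho$ for some $\tilde\rho$ of degree $135$, whose reduction $\rho$ lies in $A^{\ge3}$. Apply $Q_1$ and use \eqref{Q1}. Modulo $\lambda$ we get $e_1\,\partial p/\partial a+Y\,\partial p/\partial e_3=0$, that is,
\[
g_3=0,\qquad Yg_4=-\partial g_2/\partial a.
\]
This is an identity of polynomials, so it also holds for the lifts. What remains is $\lambda$ times a class reducing to $X\,\partial p/\partial e_2+Q_1\rho$. This element therefore lies in $\cB_2$, and so is nilpotent. In $E_2$ we have $Q_1e_1=Q_1e_2=0$, $Q_1e_3=Y$ and $Q_1(Xf)\in ke_1e_2$. Reducing modulo nilpotents, we find
\[
Xg_2+Y\rho_3=0,
\]
where $\rho_3$ is the coefficient of the monomial $e_3$ in $\rho\in\cE_X$. Thus $g_2$ has degree $114$ and is divisible by $X^2Y$ in $C$. So $g_2=uX^2Y$ with $u=\kappa_0+\kappa ac$, and then $g_4=-\kappa y_{48}$ and $\rho_3=-uX^3$.

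Suppose that $u=0$. Then $d_rN=ge_1$ with $g$ a nonzero polynomial. The element $\wp^3N$ has degree $120$ and filtration $3$, so it lies in $A$, and $\wp^3(ge_1)=0$. In $E_2$ we have $\wp^1e_1=\wp^2e_1=0$ and $\wp^3e_1=e_2$. Multiplying by $e_1$ gives $ge_1e_2=0$, which is false. So $u\ne0$. Then $p$ has filtration $7$, so $r=2$. Also $g_1=0$, as no monomial in $a,X,Y,y_{48}$ has degree $126$ and filtration $6$.

Suppose that $\kappa=0$. Then $XYe_2$ is a boundary, so $\tX^2\tY\te_2\in H^{135}BG$ has filtration at least $8$. In degree $135$, the $E_2$--term is spanned by products of monomials in $a,X,Y,y_{48}$ with basis elements of $\Phi$. Those which are not multiples of $a^3$, $e_1$ or $e_3$ are
\[
X^2Ye_2,\qquad ay_{48}Ye_2,\qquad y_{48}Y\cdot Xf,\qquad y_{48}X\cdot Yf',
\]
and they have filtration $7$. So $\tX^2\tY\te_2\in(a^3,\te_1,\te_3)$, contrary to Proposition \ref{detect}(1).

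Finally $\tilde p\te_2=0$, so $\tX\Delta(Ne_2)=\tX\eta\te_2=\lambda\tilde\rho\te_2$. Hence $d_3(Ne_2)=\rho e_2/X$, which gives the last assertion.
\end{proof}

The values of $\kappa_0$ and $\kappa$ will not matter. As $\mu$ is not a zero divisor, the kernel of $\theta\delta$ is $Z^+$. Note that the boundaries of filtration at most $6$ lie in $A$, and that those of filtration at most $5$ have degree $109$ or $145$.

\begin{Lemma}\label{e4}
The element $N'e_2$ and suitable $(N'e_2)^\flat$ and $W^\flat$ are permanent cycles. There are permanent cycles $g,g'$ of filtration $6$ with $g\equiv\beta g'\equiv Ne_2e_3$ modulo $A$.
\end{Lemma}

\begin{proof}
By Kraines \cite{Kr}, $\langle x,x,x\rangle$ contains $\pm\beta\wp^mx$ for a mod $3$ class $x$ of degree $2m+1$. For $x=\te_3$ this is $\pm\beta\wp^1\te_4=\mp Q_1\te_4$, and the indeterminacy $\te_3H^{113}BG$ has filtration at least $6$. So $Q_1\te_4$ has leading term $\pm W$, and $\xi_4,\te_4,\wp^1\te_4$ have filtration at most $5$.

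In degree $165$ and filtration at most $5$, a basis is $N'e_2,Ne_3$, and $d_2(Ne_3)\ne0$. So $\te_4$ has leading term $\pm N'e_2$. In degrees $164$ and $169$, the $E_2$--term begins in filtrations $4$ and $5$. So the leading terms of $\xi_4$ and $\wp^1\te_4$ are $\pm(N'e_2)^\flat$ and $\pm W^\flat$.

The classes $\te_2\te_4$ and $\xi_2\te_4$ have filtration at least $6$. Let $g$ and $g'$ represent them in filtration $6$. Then $\beta g'\equiv g$ modulo $A$, and $g\in kNe_2e_3+A$ by its bidegree. From $Q_1(\te_2\te_4)=\tX\te_4-\te_2Q_1\te_4$ in $H^*BG$ we get
\[
Q_1g\equiv\pm XN'e_2\pm We_2\not\equiv0\mod A.
\]
But $Q_1$ preserves $A_X$, whose generators have degree at most $62$. So $g\notin A$, and we adjust the sign.
\end{proof}

\begin{Lemma}\label{kudo}
We have $d_3(N^3)=0$, and $d_3(N^2e_2)\equiv\pm u^2X^2Y^3$ modulo nilpotents.
\end{Lemma}

\begin{proof}
These are forms of Kudo's transgression theorem. The class $N$ is a map to $\cR$ from the complex $K=k[\lambda]\{n,\eta\}$ with $dn=\lambda\eta$. It induces $(K^{\otimes3})_{h\Sigma_3}\to\cR$. Grade the cohomology of the source modulo $\lambda$ by the number of factors $\eta$; then $d_r$ raises this number by $r-1$. We have $d_2(n^3)=3n^2\eta=0$. The part with two factors $\eta$ is zero, because $\eta$ has odd degree. So $d_3(N^3)=0$.

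Now work with cochains in a dg model of $\cR$, and choose $v$ with $dv=\eta^2$. The cocycle $\zeta=n\eta-\lambda v$ reduces to $NX\theta$, so $\Delta(N^2)\equiv2\zeta$ modulo $\lambda\pi$. Since $\lambda\eta=0$ in $\pi$ and $d(nv)=\lambda\eta v+n\eta^2$, we have in $\pi$
\[
\Delta(N^2X\theta)=2\zeta\eta=-2\lambda(\eta v+v\eta).
\]
So $d_3(N^2X\theta)$ lies in $\pm\langle X\theta,X\theta,X\theta\rangle$. As $X\theta=(X\mu)e_2$, this Massey product contains $\pm(X\mu)^3Y$, and its indeterminacy is nilpotent. Now divide by $X\mu\equiv uXY$.
\end{proof}

\begin{Proposition}\label{d3}
After inverting $X$, the kernel of $d_3$ on $Z^+_X$ is $Z_X$. Moreover, for any integer $j$:
\begin{enumerate}
\item if $x\in\cE_X$ and $d_2x$ has height greater than $j$, then the components of $x$ of height less than $j$ lie in $Z^+_X$;
\item if $x\in Z_X^+$ and $d_3x$ has a representative of height greater than $j$, then the components of $x$ of height less than $j$ lie in $Z_X$.
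\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\mu_0=\kappa c(aY+e_1e_3)$ be the component of $\mu$ of lowest height. The map $e_2\mu_0\delta$ raises height by $1$ and also has kernel $Z^+_X$. This proves (1). It also shows that the lowest component of any element of $(\cB_2)_X$ lies in $\mu_0L\{e_2,Ne_2\}$.

By the preceding lemmas and the identity $YNe_2=XN'e_2-We_2$, the map $d_3$ is $L$--linear and kills $Z_X$. Let $\alpha_0e_2$ and $\gamma_0$ be the components of $d_3(Ne_2)$ and $d_3(N^2e_2)$ of lowest height, namely $2$. Both remaining assertions follow from this claim: if $p,p'\in L$ and
\[
p\alpha_0e_2+p'\gamma_0\in\mu_0L\{e_2,Ne_2\},
\]
then $p'=0$ and $p\in(Y,e_3)$.

Modulo nilpotents $\gamma_0\equiv\pm a^2c^2X^2Y^3$. So $\gamma_0$ is not a zero divisor modulo $e_2$, and $p'=0$. The ideal $\{p\mid p\alpha_0\in\mu_0L\}$ contains $Y$ and $e_3$, because $d_3$ kills $Z_X$. If it were larger than $(Y,e_3)$, it would contain some $p_0e_1f$ with $p_0\in O$ not divisible by $Y$. Then
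\[
p_0aX^2e_1e_3f=(aY+e_1e_3)(p_1f+p_2e_1e_3f+\cdots),\qquad p_i\in O.
\]
The coefficient of $f$ gives $p_1=0$. That of $e_1e_3f$ then gives $p_0X^2=Yp_2$, a contradiction.
\end{proof}

In particular, every $d_3$--cycle in $\cE^{\ge0}$ lies in $Z$.

\section{Proof of Theorem \ref{main}}

We prove the following more precise statement.

\begin{Theorem}\label{cycles}
The permanent cycles in $E_2$ are the elements whose image in $\cE^{\ge0}$ lies in $Z$.
\end{Theorem}

Together with Proposition \ref{d3}, this shows that every $d_3$--cycle is permanent. In nonnegative height, the elements of lowest degree in $\cE/Z^+$ and in $Z^+/Z$ are $N$ and $Nfe_2$. So Theorem \ref{main} follows.

Call an element of $Z$ of height $h$ \emph{good} if it is the image of a permanent cycle in $E_2(\cJ^h)$. By Lemma \ref{level}(3), a permanent cycle of height $0\le h\le3$ is good. By the pairings of Section 3, a monomial of nonnegative height in good elements is a permanent cycle. So it suffices to show that the generators in Proposition \ref{Z}(2) are good.

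\medskip\noindent\textbf{Step 1.} We show that $c$ is good. Let $\cM$ be the fibre of
\[
\cR^{\oplus3}\to\cR^{\oplus2},\qquad(v_0,v_1,v_2)\mapsto(\tY v_0-\tX v_1,\ \tY v_1-\tX v_2),
\]
shifted so that, omitting filtrations, there is an exact sequence
\[
\pi^{48}\oplus\pi^{84}\oplus\pi^{120}\xrightarrow{\varphi}\pi^{110}\oplus\pi^{146}\to\pi^{-3}(\cM)\to\pi^{49}\oplus\pi^{85}\oplus\pi^{121}\xrightarrow{\varphi'}\pi^{111}\oplus\pi^{147}.
\]
We claim that $\pi^{-3}(\cM)$ has no $\lambda$--torsion.

The permanent cycles of degrees $110$ and $146$ lie in $Z$, hence in $A$. By Lemma \ref{low}, the reductions of the $v_i$ range over all of $A^{\ge0}$ in their degrees. Using $v_0$ and $v_1$, we can remove all multiples of $X$ and $Y$ from the first coordinate. Using $v_2$, we can remove all multiples of $X$ from the second. The monomials that remain are the leading terms of the twelve classes in Proposition \ref{detect}(3). So these classes generate $\operatorname{coker}\varphi$ over $k[\lambda]$. They are independent at $\lambda=1$, so $\operatorname{coker}\varphi$ is free.

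An element of $\ker\varphi'$ killed by $\lambda$ has the form $(0,0,\Delta x)$, where $x$ has degree $120$ and $Xx$ is permanent. Then $x\in Z$, so $x\in A$ and $\Delta x=0$. This proves the claim.

Lift $\tX,\tY$ to $X',Y'\in\pi(\cJ^2)$. By Lemma \ref{level}(1), $\pi^{88}(\cJ^2)\to\pi^{88}$ is injective, so $\tY X'=\tX Y'$. Therefore the map $\cJ^{-4}\to\cR^{\oplus3}$ given by evaluation on $X'\otimes X'$, $X'\otimes Y'$ and $Y'\otimes Y'$ lifts to $\psi\colon\cJ^{-4}\to\cM$. This map is an equivalence after inverting $\tX$ or $\tY$, and hence on \v Cech complexes. By (B), $E_2(\cJ^{-4})$ injects into the $E_2$--term of its \v Cech complex in heights greater than $-4$. So $E_2(\psi)$ is injective in degree $-3$.

If $\pi^{-3}(\cJ^{-4})$ had $\lambda$--torsion, it would have a torsion class with nonzero reduction. Its image under $\psi$ would contradict the claim. Hence all of $E_2(\cJ^{-4})$ in degree $-4$ is permanent. By (B), $c$ lifts to this group, so $c$ is good.

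\medskip\noindent\textbf{Step 2.} It follows that all of $A^{\ge0}$ is permanent. So we may correct $g$ and $g'$ in Lemma \ref{e4} by elements of $A$, and we see that $Ne_2e_3$ and some $(Ne_2e_3)^\flat$ are permanent. Thus every $y\in\cG$ other than $\omega e_2e_3$ is good, together with some $y^\flat$.

\medskip\noindent\textbf{Step 3.} We show that $N^3$ and $N'^3$ are permanent. The idea comes from \cite{KM07,Ka}.

In degree $324$, the algebra $Z^{\ge0}$ is spanned by $N^3$ and products of two permanent cycles of positive degree. Indeed, from a monomial of Proposition \ref{Z}(2) which involves $c$, we can split off a factor $cm$ with $m$ of height $4$. If $cm$ were the whole monomial, then on replacing $y^\flat$ by $y$ we would get a product of elements of $\cG$ of height at most $5$ and degree $328$ or $329$. Only nonzero such products are needed for spanning. But a nonzero product of height at most $5$ has degree at most $305$ if at most one factor has degree $\ge165$, and degree at least $335$ otherwise.

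Suppose that $N^3$ is not permanent. Then $H^{324}BG$ is spanned by decomposable classes and the image of $H(\cT^\vee)$, which accounts for $\mathfrak t$. A nontoral elementary abelian subgroup has no fixed point on $G/T'$. By the localization theorem, the image of $H(\cT^\vee)$ restricts to zero on it.

By \cite[Proposition 3.2(5)]{KM07} and its proof, the polynomial invariants of the nontoral subgroup $E^{5a}_{E_8}$ under its Weyl group are generated by four polynomials in the coordinates $t_2,\dots,t_5$ and one class of degree $324$. Let $\mathbb Z/3$ be the subgroup on which $t_2,\dots,t_5$ vanish. Then all classes in $H^nBG$ with $0<n\le324$ restrict to nilpotent classes on $\mathbb Z/3$. The total Chern class of the adjoint representation restricts to $(1-t_1^2)^m$ with $0<m\le124$. Its first nonconstant term has degree at most $4\cdot81=324$, a contradiction.

So $N^3$ is permanent, and so is $\wp^{27}(N^3)=(\wp^9N)^3=\pm N'^3$.

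\medskip\noindent\textbf{Step 4.} It remains to treat $\omega e_2e_3$ and $f\omega e_2e_3$. They are not needed to generate $Z_X$ or $Z_Y$, since $\ker\delta^2$ is spanned over $\ker\delta$ by $1,N$ after inverting $X$, and by $1,N'$ after inverting $Y$. So in both localized spectral sequences $d_3$ has kernel $Z$, and $d_r=0$ for $r\ge4$.

\begin{Lemma}\label{tors}
Let $j\ge3$ and $r\in\{2,3\}$. If $y\in\cE^{>j}$ lies in $(\cB_r)_X$ and in $(\cB_r)_Y$, then $y\in\cB_r(\cJ^j)$.
\end{Lemma}

\begin{proof}
Let $r=3$. After either localization, $d_3$ is an isomorphism $Z^+/Z\to\cB_3/\cB_2$. So $y=d_3x$ for a unique $x\in\check H^0(Z^+/Z)$. By Proposition \ref{d3}(2), and since $Z^+/Z$ has no $X$--torsion, $x$ has height at least $j$. By Proposition \ref{Z}(3), it lifts to an element of $\check H^0Z^+=Z^+$ of height at least $j$. This is a $d_2$--cycle for $\cJ^j$. Subtracting a representative of its $d_3$ from $y$, we are reduced to the case $r=2$. That case is proved in the same way, with $\cE/Z^+$ in place of $Z^+/Z$.
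\end{proof}

Let $x\in Z$ have height $j\ge3$. In the spectral sequence of $\cJ^j$ we have $d_2x=0$. Each later differential of $x$ vanishes after inverting $X$ or $Y$, and so vanishes by Lemma \ref{tors}. Thus $x$ is good. This applies to $f\omega e_2e_3$ and $\omega e_2e_3$, which have heights $3$ and $4$. This completes the proof of Theorems \ref{cycles} and \ref{main}.

\section{Proofs of Theorems \ref{series} and \ref{appl}}

\begin{proof}[Proof of Theorem \ref{series}]
Let $C_h$ and $Z_h$ be the Poincar\'e series of $C^h$ and $(C\cap Z)^h$. Let $\chi$ be the product in the statement; it is the quotient of the Poincar\'e series of $S$ by that of $\Gamma$. The Euler characteristic of the cobar complex of $\Gamma$ with coefficients in $S$ gives
\[
\sum_{h\ge0}(-t)^{-h}P\big(H^h(D;S)\big)=\chi.
\]
So, by Propositions \ref{E2} and \ref{Z}(2),
\[
P(E_2)=\chi+\sum_{h\ge1}\big(1-(-t)^{-h}\big)(C_h+t^{-1}C_{h+1})=\chi+(1+t^{-1})\sum_{h\ge1}C_h.
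\]
By Theorem \ref{cycles},
\begin{align*}
P(E_\infty)&=P(E_2)-(1+t)\sum_{h\ge0}\big(C_h-Z_h+t^{-1}(C_{h+1}-Z_{h+1})\big)\\
&=\chi+(1+t^{-1})\sum_{h\ge1}(Z_h+tZ_{h-1}-tC_{h-1}).
\end{align*}
By Proposition \ref{Z}(1), $C(t,z)$ and $Z(t,z)$ are the series of $C/(c)$ and $(C\cap Z)/(c)$, with $z$ recording height. Restoring the powers $c^i$, which contribute $(tz)^{-4i}$, gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{appl}]
(1) Let $y\in(H^nBT)^{W_G}$ be nonzero. Then $4\mid n$ and $y\in H(\cT)$. The group $H(\cT\otimes\cT)=H_G^*(G/T'\times G/T')$ injects into $H^*_T(G/T)$, and hence into $\prod_{W_G}H^*BT$. So $y\otimes1=1\otimes y$. Therefore the boundary of $y$ in $H^{n+1}(\cJ)$ maps to zero in $H(\cJ\otimes\cT)$. It lifts to $H(\cJ^2)$, and then to $H(\cJ^4)$ by Lemma \ref{level}(1). The lift maps to zero in $H^{n+1}BG$.

By Theorem \ref{main} and Lemma \ref{tors} with $j=4$, the map $E_\infty(\cJ^4)\to E_\infty$ is injective in degree $n+1$. So the lift is zero, and $y$ comes from $H^nBG$.

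(2) We first show that $\tilde W\te_1\te_2\in H^{200}BG$ is not of the form $\tX v_1+\tY v_2$. The classes $v_1,v_2$ would have degrees $174$ and $138$, and hence filtration at least $5$. There are no boundaries in degree $200$ and filtration $7$, because the elements of height $3$ and filtration at most $5$ lie in $A$. So $We_1e_2=Xz_1+Yz_2$ with $z_1,z_2\in Z$. Then $z_2+Ne_1e_2$ is $X$ times an element of degree $112$ and filtration $3$, which lies in $A$. This is impossible, since $Ne_1e_2\notin Z$.

Let $\mathcal K$ be the tensor product of $\cJ^{-1}$ with the cones of $X'$ and $Y'$. It is the total complex of
\[
\cJ^{-1}\to(\cJ^{-1}\otimes\cJ^2)^{\oplus2}\to\cJ^{-1}\otimes\cJ^4.
\]
Its $E_2$--term is the hypercohomology of $D$ with coefficients in a complex concentrated in heights $1,2,3$. It vanishes after inverting $X$ or $Y$, so by (B) it vanishes in heights greater than $3$. In particular $H^{200}(\mathcal K)=0$.

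By Lemma \ref{level}(3), $\tilde W\te_1\te_2$ lifts to $H(\cJ^4)$. Let $w$ be the image of a lift in $H(\cJ^{-1}\otimes\cJ^4)$. The four projections $\cJ^4\to\cJ$ are homotopic, since their differences come from $\pi^{-1}(\cJ^{-4}\otimes\cT)=0$. Following one of them by evaluation gives a map $\cJ^{-1}\otimes\cJ^4\to\cR$. It sends $w$ to $\tilde W\te_1\te_2$, and it sends the image of the middle term into $(\tX,\tY)$. So $w$ does not come from the middle term. As $w$ vanishes in $H(\mathcal K)$, there is a nonzero class $\tau\in H^{113}(\cJ^{-1})$ killed by $X'$ and $Y'$, and hence by $\tX$.

The fibre of $\cR\to\cJ^{-1}$ is $\cT^\vee$. By Lemma \ref{level}(1), $\tau$ is a class in $H^{113}BG$, and $\tX\tau=0$ there. Having odd degree, $\tau$ vanishes on $T$.

By \cite{AGMV} there are two conjugacy classes of maximal nontoral elementary abelian $3$--subgroups, both of rank $5$. Consider $\Pi$ and $E^3_{F_4}\times(\mathbb Z/3)^2\subset F_4\times G_2$. The nonpolynomial part of $a$ is $\pm\beta(u\sigma)$ on the first, and $\pm\beta(u_1u_2u_3)$ on the second \cite[Section 4]{KM12}. So these subgroups are nontoral and not conjugate, and they represent the two classes. On both, $\tX=Q_1Q_2a$ is a nonzero polynomial and hence not a zero divisor. Thus $\tau$ vanishes on both.
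\end{proof}

\end{document}
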